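\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{fact}{Fact}
\renewcommand{\thefact}{\Roman{fact}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}\ \ }
\newcommand{\pend}{\hfill$\Box$\bigskip}

\title{A normed space and its dual.\\ The Order of the Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This note concerns the Banach--Mazur distance between a real
$n$--dimensional normed space $X$ and its dual. Write $d_X=d(X,l_2^n)$ and
$$
\Delta(n)=\max\{d(X,X^*)\,:\,\dim X=n\}.
$$
John's theorem gives $d(X,X^*)\le d_X^2\le n$, and the space $l_1^n$ shows
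that $\Delta(n)\ge c\sqrt n$.

In [Gl], Gluskin used random quotients of $l_1^N$ to produce pairs of
$n$--dimensional spaces at distance of order $n$. Such spaces carry very few
well bounded operators. Mankiewicz and Szarek [M-S] measured this scarcity by
Gelfand numbers, and they also found a limit to it: well bounded projections
of rank about $\sqrt n$ survive on all generic quotients. For the pair
$X,X^*$ there is a limitation which applies to every space, random or not.
Bourgain and Milman [B-M] proved that
$$
\Delta(n)\le C\,n^{5/6}(\log n)^{\gamma}
$$
with numerical constants $C,\gamma$. As far as we know, neither the exponent
$5/6$ nor the lower bound $c\sqrt n$ has been improved since. In the
neighbouring problem of the distance to the cube, random spaces exceed
$\sqrt n$ by a power of $n$ ([Ti]; see [Fr] for recent work).

We show that for the distance to the dual the right exponent is $1/2$, but
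that the bound $O(\sqrt n)$ is false. For all $n\ge2$,
$$
c\,\sqrt{n\log n}\ \le\ \Delta(n)\ \le\ C\,\sqrt n\,\log^2 n .
$$
We do not determine the exact power of the logarithm. The upper bound is a
case of the dimension free inequality $d(X,X^*)\le C\,d_X\log^2(2d_X)$. Its
proof also shows that every $n$--dimensional space lies within
$Cn^{1/4}\log n$ of a space isometric to its own dual, and here the exponent
$1/4$ is optimal (Section 3). The main tool is a splitting theorem: {\em any}
Euclidean structure on $X$ is an orthogonal sum of logarithmically many
pieces, each of which, however small its dimension, behaves as if it were in
$\ell$--position (Section 2). The lower bound comes from a direct sum of about
$\log n$ random spaces which have generic vertices and generic facets at the
same time (Section 4).

Our general references are [Pi] and [T]. The letters $c,C$ stand for positive
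numerical constants whose values may change from line to line.

\section{Gaussian averages. Random symmetries.}

Let $|\cdot|$ be the Euclidean norm on $\R^n$ and $B_2^n$ its unit ball. If
$X=(\R^n,\|\cdot\|)$, we use the scalar product to write
$X^*=(\R^n,\|\cdot\|_*)$. Throughout Sections 1 and 2, $a$ and $b$ are numbers
such that
\begin{equation}\label{ab}
b^{-1}|x|\le\|x\|\le a|x|,\qquad\mbox{and hence}\qquad
a^{-1}|x|\le\|x\|_*\le b|x| .
\end{equation}
For a matrix $A$ we denote by $s_1(A)\ge s_2(A)\ge\dots$ its singular numbers,
by $\|A\|_{op}=s_1(A)$ its Euclidean operator norm and by $hs(A)$ its
Hilbert--Schmidt norm. With $g$ a standard Gaussian vector in $\R^n$, put
$$
\ell_X(A)=\left(\E\|Ag\|^2\right)^{1/2}.
$$
This is a norm on $n\times n$ matrices. By rotational invariance and
convexity,
\begin{equation}\label{ideal}
\ell_X(AV)\le\ell_X(A)\,\|V\|_{op}.
\end{equation}

We need two known results. The first combines the duality of Figiel and
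Tomczak-Jaegermann [F-T] with Pisier's bound on the $K$--convexity constant
([Pi], Chapters 2 and 3). The second is the Sudakov--Fernique inequality
([L-T], Section 3.3).

\begin{fact}\label{Kconv}
For every $n\times n$ matrix $F$,
$$
\ell_X(F)\le C\log(2d_X)\,\sup\{\tr(F^TA)\,:\,\ell_{X^*}(A)\le1\}.
$$
\end{fact}

\begin{fact}\label{SF}
If two centered Gaussian processes with continuous paths on a compact metric
space satisfy $\E(Z_s-Z_t)^2\le\E(Y_s-Y_t)^2$ for all $s,t$, then
$\E\sup Z_t\le\E\sup Y_t$.
\end{fact}

Estimating distances by random orthogonal maps, through Chevet's inequality
[Ch], is a classical method (see [B-G], [D-M-T], [B-M]). The next lemma is a
block diagonal and symmetric variant of it.

\begin{lemma}\label{random}
Let $\R^n=E_1\oplus\dots\oplus E_J$ be an orthogonal decomposition, with
projections $P_j$ and dimensions $k_j\ge1$, and let $t_1,\dots,t_J>0$. Then
there is an invertible symmetric matrix $T$ such that
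\begin{align*}
\|T:X\to X^*\|&\le 63\,b\ \ell_{X^*}\Big(\sum_j t_jk_j^{-1/2}P_j\Big),\\
\|T^{-1}:X^*\to X\|&\le 63\,a\ \ell_{X}\Big(\sum_j t_j^{-1}k_j^{-1/2}P_j\Big).
\end{align*}
\end{lemma}

\pf{Proof}
Choose, independently for each $j$, a uniformly distributed orthonormal basis
$e_1,\dots,e_{k_j}$ of $E_j$, and let $h_j=\lfloor k_j/2\rfloor$. Let $E_j'$
be spanned by the first $h_j$ vectors and $E_j''$ by the next $h_j$. Let $U_j$
send $e_i$ to $e_{h_j+i}$ for $i\le h_j$ and vanish on $(E_j')^\perp$. Put
$\theta_j=e_{k_j}$ if $k_j$ is odd, and $\theta_j=0$ otherwise. The symmetric
matrices
$$
S_j=U_j+U_j^T+\theta_j\otimes\theta_j
$$
satisfy $S_j^2=P_j$, so $T=\sum t_jS_j$ has inverse $\sum t_j^{-1}S_j$. Let
$R=\sum t_jk_j^{-1/2}P_j$. It is enough to prove
\begin{equation}\label{mean}
\E\|T:X\to X^*\|\le 21\,b\,\ell_{X^*}(R).
\end{equation}
Indeed, (\ref{mean}) applied to $X^*$ and $(t_j^{-1})$ gives the corresponding
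bound for $T^{-1}$. By Markov's inequality, each assertion of the lemma then
fails with probability at most $1/3$. In the rest of the proof, norms of
matrices are taken from $X$ to $X^*$.

Condition on the subspaces $E_j',E_j''$. For $k_j\ge2$, $U_j$ is then a
uniformly distributed isometry of $E_j'$ onto $E_j''$. We may realize it as
the polar factor of a standard Gaussian operator
$G_j=U_j|G_j|:E_j'\to E_j''$. The two factors are independent, and
$\E|G_j|=\gamma_j\Id_{E_j'}$ for a scalar $\gamma_j$. Since
$\E\tr|G_j|^2=h_j^2$ and $\E\tr|G_j|^4=h_j^2(2h_j+1)\le3h_j^3$, H\"older's
inequality yields $\gamma_j\ge\sqrt{h_j/3}\ge\sqrt{k_j}/3$. By Jensen's
inequality,
$$
\E\Big\|\sum_j t_jU_j\Big\|\le\E\sup_{\|x\|,\|y\|\le1}Z_{x,y},\qquad
Z_{x,y}=\sum_{k_j\ge2} t_j\gamma_j^{-1}\langle G_jx,y\rangle .
$$
Vectors in the unit ball of $X$ have length at most $b$. Therefore
\begin{align*}
\E(Z_{x,y}-Z_{x',y'})^2
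&\le\sum_j\frac{9t_j^2}{k_j}\,b^2\big(|P_j(x-x')|+|P_j(y-y')|\big)^2\\
&\le18\,b^2\big(|R(x-x')|^2+|R(y-y')|^2\big).
\end{align*}
We apply Fact \ref{SF} with
$Y_{x,y}=\sqrt{18}\,b\,(\langle Rg,x\rangle+\langle Rg',y\rangle)$, where $g'$
is an independent copy of $g$, and obtain
$\E\|\sum t_jU_j\|\le9b\,\ell_{X^*}(R)$. The transposed sum has the same norm.

For the remaining term, the Cauchy--Schwarz and Khinchin inequalities give
$$
\Big\|\sum_j t_j\theta_j\otimes\theta_j\Big\|
\le b\sup_{\|y\|\le1}\Big(\sum_jt_j^2\langle\theta_j,y\rangle^2\Big)^{1/2}
\le\sqrt2\,b\ \mathop{\rm Ave}_{\pm}\Big\|\sum_j\pm t_j\theta_j\Big\|_* .
$$
The $\theta_j$ are independent and symmetric. For odd $k_j$ they are
distributed as $P_jg/|P_jg|$. These directions are independent of the lengths
$|P_jg|$, and $\E|P_jg|\ge\sqrt{k_j/3}$. By Jensen's inequality and
(\ref{ideal}), the expectation of the last expression is thus at most
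$$
\sqrt2\,b\ \E\Big\|\sum_{k_j\ {\rm odd}}\frac{t_j}{\E|P_jg|}\,P_jg\Big\|_*
\le\sqrt6\,b\,\ell_{X^*}(R).
$$
As $9+9+\sqrt6<21$, (\ref{mean}) follows.
\pend

\section{The splitting theorem.}

To profit from Lemma \ref{random} we need a Euclidean structure for which both
$ab$ and the Gaussian averages are small. In general these two demands lead to
different ellipsoids. The following theorem allows us to keep the first one.

\begin{thm}\label{split}
Let $X=(\R^n,\|\cdot\|)$ satisfy {\rm (\ref{ab})}. There are an orthogonal
decomposition $\R^n=E_1\oplus\dots\oplus E_J$ with $J\le C\log(2ab)$ and
numbers $c_j>0$ such that, in the notation of Lemma \ref{random},
$$
\ell_{X^*}\Big(\sum_jc_jP_j\Big)\ \ell_X\Big(\sum_j\frac1{c_jk_j}P_j\Big)
\le C\log(2ab)\log(2d_X).
$$
In particular, $\ell_X(P_j)\,\ell_{X^*}(P_j)\le Ck_j\log^2(2ab)$ for every
$j$.
\end{thm}

If one merely groups the axes of the $\ell$--ellipsoid according to their
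length, the last inequality comes out with $n$ in place of $k_j$, which is too
weak for the small pieces. The reason is that Lewis' argument [L], which
maximizes a determinant, gives the same weight to all axes. We need the same
weight for all {\em groups} of axes, and the groups are not known in advance.
We therefore replace maximization by a fixed point. Let ${\cal P}$ be the set
of symmetric positive definite $n\times n$ matrices. For $F(D)=D^{-1}$ the
next lemma is that of Lewis.

\begin{lemma}\label{fixed}
Let $\alpha$ be a norm on $n\times n$ matrices with $\alpha(AU)=\alpha(A)$ for
orthogonal $U$. Let $F:{\cal P}\to{\cal P}$ be continuous. Assume that, for
every $D$, the matrices $F(D)$ and $D$ commute and the eigenvalues of $DF(D)$
lie in $[\frac1{2n},1]$. Then there is $D\in{\cal P}$ with $\alpha(D)\le1$
such that
$$
\tr\big(F(D)A\big)\le\tr\big(F(D)D\big)\,\alpha(A)
\qquad\mbox{for every matrix }A.
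$$
\end{lemma}

\pf{Proof of Theorem \ref{split}}
Fix a continuous nonincreasing function $\chi$ on $[0,\infty)$ which equals
$1$ on $[0,1]$ and $0$ on $[1+\frac1n,\infty)$. For $z\in\R^n$ let
$\|z\|_{1,\infty}=\max_m m\,z_m^*$, where $z^*$ is the nonincreasing
rearrangement of $(|z_m|)$. If $D\in{\cal P}$ has eigenvalues
$\lambda_1\ge\dots\ge\lambda_n$, set
$$
w_D(t)=\big\|\big(\lambda_m\,\chi(\lambda_m/t)\big)_{m\le n}\big\|_{1,\infty},
\qquad t>0 .
$$
This function is nondecreasing in $t$ and jointly continuous in $(D,t)$, and
$\lambda_i\le w_D(\lambda_i)\le2n\lambda_i$. Hence $F(D)=w_D(D)^{-1}$, defined
by functional calculus, satisfies the hypotheses of Lemma \ref{fixed}.

Let $D$ be given by that lemma for $\alpha=\ell_{X^*}$. We work in an
orthonormal basis of eigenvectors of $D$ and write
$$
w_i=w_D(\lambda_i),\qquad F=F(D)={\rm diag}(1/w_i),\qquad
\tau=\tr(FD)=\sum_i\frac{\lambda_i}{w_i}.
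$$
Thus $w_1\ge\dots\ge w_n$ and
\begin{equation}\label{lewis}
\ell_{X^*}(D)\le1,\qquad \tr(FA)\le\tau\,\ell_{X^*}(A)\quad\mbox{for all }A .
\end{equation}

\medskip
{\bf Claim 1}. $\tau\le C\log(2ab)$.

\medskip
We may assume that $\tau\ge1$. Put $\Lambda=hs(D)$ and $\Phi=hs(F)$. By
(\ref{ab}) and (\ref{lewis}), $\Lambda\le a\,\ell_{X^*}(D)\le a$ and
$\Phi^2\le\tau\,\ell_{X^*}(F)\le\tau b\,\Phi$. Together with the
Cauchy--Schwarz inequality this gives
\begin{equation}\label{range}
1\le\tau\le\Lambda\Phi\le ab\,\tau .
\end{equation}
We sort the indices by the size of the nonincreasing sequence
$\rho_i=\lambda_iw_i$. Since $\lambda_i/w_i=\lambda_i^2/\rho_i=\rho_i/w_i^2$,
the indices with $\rho_i\ge\Lambda^2$ contribute at most $1$ to $\tau$, and so
do those with $\rho_i<\Phi^{-2}$.

Next, suppose that $\{i:\rho\le\rho_i<2\rho\}=\{p,\dots,q\}$ for some
$\rho>0$. The definition of $w_D$ shows that $w_p\ge(q-p+1)\lambda_q$. Since
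also $\lambda_pw_p<2\lambda_qw_q$, we get
$$
\sum_{i=p}^q\frac{\lambda_i}{w_i}\le(q-p+1)\frac{\lambda_p}{w_q}
\le2(q-p+1)\frac{\lambda_q}{w_p}\le2 .
$$
The interval $[\Phi^{-2},\Lambda^2)$ is covered by at most
$1+2\log_2(\Lambda\Phi)$ intervals of the form $[\rho,2\rho)$. By
(\ref{range}), $\tau\le4+4\log_2(ab\,\tau)$, and Claim 1 follows.

\medskip
{\bf Claim 2}. There are a partition of $\{1,\dots,n\}$ into intervals $I_j$
of cardinalities $k_j$, and numbers $c_j>0$, such that
\begin{equation}\label{blocks}
c_j\le\lambda_i\quad\mbox{and}\quad w_i\le{\rm e}\,c_jk_j
\qquad\mbox{for all }i\in I_j .
\end{equation}

Call $p\in\{0,\dots,n\}$ a cut if $p\in\{0,n\}$ or
$\lambda_p\ge(1+\frac1n)\lambda_{p+1}$. Suppose that $\{1,\dots,p\}$ has
already been partitioned, where $p<n$ is a cut (initially $p=0$). The factor
$\chi(\lambda_m/\lambda_{p+1})$ is $0$ for $m\le p$ and $1$ for $m>p$. Hence
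$w_{p+1}=r\lambda_{p+r}$ for some $1\le r\le n-p$. Let $q$ be the smallest cut
with $q\ge p+r$. Then
$\lambda_{p+r}\le(1+\frac1n)^n\lambda_q\le{\rm e}\lambda_q$. Take
$I_j=\{p+1,\dots,q\}$ as the next interval, and $c_j=\lambda_q$. For
$i\in I_j$ we have $\lambda_i\ge c_j$ and
$w_i\le w_{p+1}=r\lambda_{p+r}\le{\rm e}\,c_jk_j$. Continuing from the cut $q$
proves Claim 2.

\medskip
Let $E_j$ be spanned by the eigenvectors with indices in $I_j$. By
(\ref{blocks}), each $I_j$ contributes at least $1/{\rm e}$ to $\tau$, so
$J\le{\rm e}\tau$. By (\ref{blocks}), (\ref{ideal}), (\ref{lewis}) and Fact
\ref{Kconv},
$$
\ell_{X^*}\Big(\sum_jc_jP_j\Big)\le1,\qquad
\ell_X\Big(\sum_j\frac1{c_jk_j}P_j\Big)\le{\rm e}\,\ell_X(F)
\le C\tau\log(2d_X).
$$
Claim 1 now gives the main assertion. The last one follows from (\ref{ideal})
and $d_X\le ab$.
\pend

\pf{Proof of Lemma \ref{fixed}}
Let $\delta=1/\alpha(\Id)$ and $\varepsilon=\delta/(4n^2)$. The set
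$$
{\cal C}=\{D\in{\cal P}\,:\,D\ge\varepsilon\Id,\ \alpha(D)\le1\}
$$
is compact and convex, and it contains $\delta\Id$. Let $\Pi$ be the nearest
point map onto ${\cal C}$ for the Hilbert--Schmidt norm. By Brouwer's theorem
there is $D\in{\cal C}$ with $D=\Pi(D+F(D))$. For $F=F(D)$ this means that
\begin{equation}\label{vi}
\tr(FD')\le\tr(FD)\qquad\mbox{for all }D'\in{\cal C}.
\end{equation}
Let $\lambda$ be the least eigenvalue of $D$. Taking $D'=\delta\Id$ we find
$$
\frac{\delta}{2n\lambda}\le\delta\tr F\le\tr(FD)\le n,
$$
so $\lambda\ge2\varepsilon$.

Now let $A$ be any matrix with $\alpha(A)\le1$. Put $B=A-D$, $A_t=D+tB$ and
$D_t=(A_tA_t^T)^{1/2}$. For small $t\ge0$ we have $D_t\ge\varepsilon\Id$, and
the polar decomposition gives $\alpha(D_t)=\alpha(A_t)\le1$. Thus
$D_t\in{\cal C}$. The square root is smooth on ${\cal P}$, so
$D_t=D+tH+O(t^2)$, where
$$
DH+HD=BD+DB^T ,
$$
and (\ref{vi}) gives $\tr(FH)\le0$. In an orthonormal basis which diagonalizes
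both $D$ and $F$, the last equation shows that $H$ and $B$ have the same
diagonal. Hence $\tr(FB)=\tr(FH)\le0$, that is, $\tr(FA)\le\tr(FD)$.
\pend

\section{The upper estimates.}

An operator $T:X\to X^*$ is called symmetric if $(Tx)(y)=(Ty)(x)$ for all
$x,y\in X$.

\begin{thm}\label{upper}
For every finite dimensional normed space $X$ there is a symmetric isomorphism
$T:X\to X^*$ with
$$
\|T\|\,\|T^{-1}\|\le C\,d_X\log^2(2d_X).
$$
In particular, $d(X,X^*)\le C\sqrt n\,\log^2n$ whenever $\dim X=n\ge2$.
\end{thm}

\begin{cor}\label{selfdual}
For every normed space $X$ of dimension $n\ge2$ there is a space $Y$,
isometric to $Y^*$, such that
$$
d(X,Y)\le C\sqrt{d_X}\,\log(2d_X)\le C'n^{1/4}\log n .
$$
\end{cor}

\noindent{\bf Remark.}
Both statements are optimal up to the power of the logarithm, and in neither
can the logarithm be omitted (Theorem \ref{lower} and Corollary \ref{far}).
It is essential that the form defined by $T$ may be indefinite. A positive
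definite form is a scalar product, and for it $\|T\|\,\|T^{-1}\|\ge d_X^2$.

\pf{Proof of Theorem \ref{upper}}
Represent $X$ on $\R^n$ so that (\ref{ab}) holds with $ab=d_X$. Take the
decomposition from Theorem \ref{split} and apply Lemma \ref{random} with
$t_j=c_j\sqrt{k_j}$. The two matrices which occur in that lemma become
$\sum c_jP_j$ and $\sum(c_jk_j)^{-1}P_j$, and the estimate follows. For the
last assertion use $d_X\le\sqrt n$.
\pend

\pf{Proof of Corollary \ref{selfdual}}
We use an averaging procedure in the manner of Asplund [A]. Let $T$ be given
by Theorem \ref{upper} and let $\kappa=\|T\|\,\|T^{-1}\|$. For a norm $M$ on
$\R^n$ put
$$
M^\#(x)=\sup\{\langle Tx,y\rangle\,:\,M(y)\le1\}.
$$
This operation reverses inequalities, and $M^{\#\#}=M$ because $T$ is
symmetric. Let $M$ be the norm of $X$. After multiplying $T$ by a scalar we
have $\kappa^{-1/2}M\le M^\#\le\kappa^{1/2}M$.

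Let $M_0$ be the largest norm dominated by $\kappa^{1/4}\min(M,M^\#)$. Then
$M_0^\#=\kappa^{-1/4}\max(M,M^\#)$. This norm is itself dominated by
$\kappa^{1/4}\min(M,M^\#)$, so
\begin{equation}\label{start}
\kappa^{-1/4}M\le M_0^\#\le M_0\le\kappa^{1/4}M .
\end{equation}
Define $M_{i+1}=\frac12(M_i+M_i^\#)$. The number $|\langle Tx,y\rangle|$ is
bounded by both $M_i^\#(x)M_i(y)$ and $M_i(x)M_i^\#(y)$. It is therefore
bounded by their geometric mean, and so by $M_{i+1}(x)M_{i+1}(y)$. Thus
$M_{i+1}^\#\le M_{i+1}$. By induction,
$$
M_i^\#\le M_{i+1}^\#\le M_{i+1}\le M_i,\qquad
M_{i+1}-M_{i+1}^\#\le\tfrac12(M_i-M_i^\#).
$$
Both sequences converge to the same norm $M_\infty$. From
$M_i^\#\le M_\infty\le M_i$ we get $M_i^\#\le M_\infty^\#\le M_i$, and hence
$M_\infty^\#=M_\infty$. This says that $T$ is an isometry of
$Y=(\R^n,M_\infty)$ onto $Y^*$. By (\ref{start}), $d(X,Y)\le\sqrt\kappa$.
\pend

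\section{Generic spaces. The lower estimate.}

We now show that a logarithmic factor is really present.

\begin{thm}\label{lower}
For every $n\ge2$ there is an $n$--dimensional normed space $X$ with
$d(X,X^*)\ge c\sqrt{n\log n}$.
\end{thm}

If $Y$ is isometric to $Y^*$, then $d(X,X^*)\le d(X,Y)^2$. So the theorem has
the following consequence.

\begin{cor}\label{far}
The space $X$ of Theorem \ref{lower} is at distance at least
$c(n\log n)^{1/4}$ from every space isometric to its dual.
\end{cor}

The space $X$ will be an $l_\infty$--sum of $J\approx\log n$ spaces of
dimension $k\approx n/J$, each at distance of order $\sqrt k$ from its dual.
The summands are chosen so different that an isomorphism $X\to X^*$ gains
nothing by mixing them. It then pays the factor $J$, rather than $\sqrt J$, to
pass from an $l_\infty$--sum to an $l_1$--sum.

The summands are built from the two systems of vectors in the next
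proposition. It is proved by a net and volume argument of Gluskin's type.
The two systems are not chosen independently, since this would cost a factor
$\sqrt{\log k}$ in (i) and cancel the gain. For a finite sequence $v=(v_l)$ in
$\R^k$ put
$$
Q_v=\conv\big(B_2^k\cup\{\pm k^{-1/6}v_l\}_l\big).
$$

\begin{prop}\label{generic}
For all sufficiently large $k$, and $N=4k$, there are
$u_1,\dots,u_N,v_1,\dots,v_N\in[-1,1]^k$ with the following properties.

{\rm (i)} $|\langle u_m,v_l\rangle|\le\sqrt k$ for all $m,l$.

{\rm (ii)} Let $A$ be a $k\times k$ matrix such that $Au_m\in Q_v$ for all
$m$, or such that $Av_l\in Q_u$ for all $l$. Then
$$
s_r(A)\le10^6\,(k/r)^4\,k^{-1/2}\qquad\mbox{for }k^{3/4}\le r\le k .
$$
\end{prop}

Its proof uses two volume inequalities, due respectively to Rogers and
Shephard [R-S] and to Vaaler [V].

\begin{fact}\label{RS}
Let $K\subset\R^k$ be a convex body, $E$ an $r$--dimensional subspace with
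orthogonal projection $P_E$, and $z\in\R^k$. Then
$$
\vol_r(P_EK)\ \vol_{k-r}\big(K\cap(z+E^\perp)\big)\le\binom kr\vol_k(K).
$$
\end{fact}

\begin{fact}\label{Va}
Every section of $[-1,1]^m$ by an $r$--dimensional linear subspace has volume
at least $2^r$.
\end{fact}

\pf{Proof of Theorem \ref{lower}}
We may assume that $n$ is large. Let $J=\lfloor\frac1{100}\log_2n\rfloor$ and
$k=\lfloor n/J\rfloor$, so that $2^{10J}\le k^{1/6}$. Take $u,v$ from
Proposition \ref{generic}. For $1\le j\le J$ put
$$
a_j=2^{-10j}k^{1/3},\qquad b_j=2^{10j}k^{1/6}.
$$
Then $a_j,b_j\le k^{1/3}$ and
\begin{equation}\label{prod}
\max(a_i,a_j)\,\max(b_i,b_j)=2^{10|i-j|}\sqrt k .
\end{equation}
Let $X_j$ be $\R^k$ with the unit ball
$K_j=\conv(H_j\cup\{\pm b_jk^{-1/2}u_m\}_m)$, where
$$
H_j=\{x\in B_2^k\,:\,|\langle x,a_jk^{-1/2}v_l\rangle|\le1
\mbox{ for all }l\}.
$$
The polar of $H_j$ is $\conv(B_2^k\cup\{\pm a_jk^{-1/2}v_l\}_l)$. Using this,
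property (i) and $a_jb_j=\sqrt k$, we see that for all $m,l$
$$
b_jk^{-1/2}u_m\in K_j\subset Q_u,\qquad
a_jk^{-1/2}v_l\in K_j^\circ\subset Q_v .
$$
We can therefore apply (ii) to suitable multiples of a matrix $A$ and of its
transpose. For $k^{3/4}\le r\le k$ and $1\le i,j\le J$ this gives
\begin{equation}\label{sing}
\begin{aligned}
s_r(A)&\le10^6(k/r)^4\,\|A:X_j\to X_i^*\|\,/\max(b_i,b_j),\\
s_r(A)&\le10^6(k/r)^4\,\|A:X_i^*\to X_j\|\,/\max(a_i,a_j).
\end{aligned}
\end{equation}

Let $X_0$ be any normed space of dimension $n-Jk<J$, and let $X$ be the
$l_\infty$--sum of $X_0,X_1,\dots,X_J$. Consider an isomorphism $T:X\to X^*$
with inverse $S$. Denote their blocks by $T_{ij}:X_j\to X_i^*$ and
$S_{ji}:X_i^*\to X_j$. Clearly $\|S_{ji}\|\le\|S\|$. Moreover, for each
integer $h$,
\begin{equation}\label{diag}
\sum_i\|T_{i,i+h}\|\le\|T\|,
\end{equation}
where the sum runs over $1\le i,i+h\le J$. To see this, choose $x_i\in K_i$
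and $y_i\in K_{i+h}$ with $\langle T_{i,i+h}y_i,x_i\rangle=\|T_{i,i+h}\|$, and
average $\langle T\sum\epsilon_iy_i,\sum\epsilon_ix_i\rangle$ over all signs
$\epsilon_i$.

\medskip
{\bf Claim}. For each $1\le i\le J$ we have
$\sqrt k\le C\|S\|\sum_{j=1}^J4^{-|i-j|}\|T_{ij}\|$.

\medskip
Put $r_j=\lceil2^{-|i-j|}k/8\rceil$. Since $2^J\le k^{1/60}$, we have
$k^{3/4}\le r_j\le k$. Removing the $r_j-1$ largest singular numbers from both
factors, we write $T_{ij}S_{ji}$ as the sum of a matrix of rank at most
$2(r_j-1)$ and a matrix of Euclidean operator norm at most
$s_{r_j}(T_{ij})s_{r_j}(S_{ji})$. Insert this, for $j\ge1$, into the identity
$$
\Id_{\R^k}=T_{i0}S_{0i}+\sum_{j=1}^JT_{ij}S_{ji}.
$$
The terms of small rank, including $T_{i0}S_{0i}$, have total rank at most
$J+\frac34k<k$. So they all vanish at some unit vector. Evaluating at that
vector and using (\ref{sing}) and (\ref{prod}), we get
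$$
1\le\sum_{j=1}^Js_{r_j}(T_{ij})\,s_{r_j}(S_{ji})
\le C\sum_{j=1}^J\frac{2^{8|i-j|}}{2^{10|i-j|}\sqrt k}\,\|T_{ij}\|\,\|S\|,
$$
which is the Claim.

\medskip
Summing over $i$ and using (\ref{diag}), we obtain
$J\sqrt k\le C\|S\|\,\|T\|$. Since $J\sqrt k\ge c\sqrt{n\log n}$, the theorem
is proved.
\pend

\pf{Proof of Proposition \ref{generic}}
Choose $(u,v)$ at random, uniformly from the set of all points of
$([-1,1]^k)^{2N}$ which satisfy (i). This distribution is symmetric in $u$ and
$v$. Conditionally on $v$, the vectors $u_m$ are independent and uniformly
distributed in the convex body
$$
K=\{x\in[-1,1]^k\,:\,|\langle x,v_l\rangle|\le\sqrt k\mbox{ for all }l\}.
$$
Fix $v$ and an integer $r\in[k^{3/4},k]$. Put
$$
\beta=\frac kr,\qquad\varepsilon=600^{-2}\beta^{-7/2},\qquad
\sigma=\frac2{\varepsilon\sqrt r}\le10^6\beta^4k^{-1/2}.
$$
Call $u$ bad if some matrix $A$ satisfies $s_r(A)\ge\sigma$ and $Au_m\in Q_v$
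for all $m$. We shall show that $u$ is bad with conditional probability at
most $2^{-rN}$. Summing over $r$ and using the symmetry, we then find that
(ii) fails with probability at most $2k\,2^{-N}<1$.

\medskip
{\bf Claim}. If $V$ is an $r\times k$ matrix with orthonormal rows, then
$Vu_m$ has density at most $(4\beta^{3/2})^r$.

\medskip
Let $E$ be the row space of $V$. By Fact \ref{RS}, the density is at most
$({\rm e}\beta)^r/\vol_r(K\cap E)$. The body $K$ is an intersection of $5k$
slabs $|\langle x,\theta_p\rangle|\le1$ with $|\theta_p|\le1$. The map
$\Theta x=(\langle x,\theta_p\rangle)_p$ from $E$ to $\R^{5k}$ is injective
and has $hs(\Theta)^2\le5k$. Hence it multiplies $r$--dimensional volume by at
most $(5\beta)^{r/2}$. It carries $K\cap E$ onto a central section of the
cube, so Fact \ref{Va} gives $\vol_r(K\cap E)\ge2^r(5\beta)^{-r/2}$. As
${\rm e}\sqrt5/2<4$, the Claim follows.

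\medskip
Next we discretize $Q_v$ by Maurey's empirical method. Each point of $Q_v$ is
within distance $1$ of a point $y$ in the convex hull of the $2N$ vectors
$\pm k^{-1/6}v_l$, which have length at most $k^{1/3}$. Sample
$\lceil k^{2/3}\rceil$ of these vectors independently, each with mean $y$.
Their average has mean square distance at most $1$ from $y$. Thus the set
${\cal Z}$ of all such averages is a $2$--net for $Q_v$. It depends on $v$
only, and for large $k$
$$
\#{\cal Z}\le(8k)^{\lceil k^{2/3}\rceil}\le{\rm e}^r .
$$

Let $\delta=\varepsilon\beta^{-1/2}$, so that
$\delta\sqrt{kN}=\varepsilon\sqrt{rN}$. In the set of $r\times k$ matrices
with orthonormal rows fix a $\delta$--net ${\cal V}$ for the norm
$\|\cdot\|_{op}$. For each $k\times N$ matrix $Z$ with columns in ${\cal Z}$,
let ${\cal H}_Z$ be the space of all products $BZ$, where $B$ is an
$r\times k$ matrix. Its dimension is at most $rk$. Fix a
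$\delta\sqrt{kN}$--net ${\cal W}_Z$ in its ball of radius $\sqrt{kN}$, both
taken in the Hilbert--Schmidt norm. By the usual volume bound, ${\cal V}$ and
${\cal W}_Z$ can be chosen with at most $(3/\delta)^{rk}$ elements each.

Let $U$ be the matrix with columns $u_m$, so that $hs(U)\le\sqrt{kN}$. Suppose
that $u$ is bad, with witness $A$. The singular value decomposition of $A$
gives an $r\times k$ matrix $B$ with $\|B\|_{op}\le1/\sigma$ such that $BA$
has orthonormal rows. Choose $V\in{\cal V}$ with $\|V-BA\|_{op}\le\delta$, and
$Z$ as above with $hs(AU-Z)\le2\sqrt N$. Then
$$
hs(VU-BZ)\le\delta\sqrt{kN}+2\sqrt N/\sigma=2\varepsilon\sqrt{rN}.
$$
So the orthogonal projection of $VU$ onto ${\cal H}_Z$ is within
$2\varepsilon\sqrt{rN}$ of $VU$, and its norm is at most $\sqrt{kN}$.
Consequently
\begin{equation}\label{near}
hs(VU-W)\le3\varepsilon\sqrt{rN}\qquad\mbox{for some }W\in{\cal W}_Z .
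\end{equation}

A Euclidean ball of radius $t\sqrt p$ in $\R^p$ has volume at most $(5t)^p$.
The columns of $VU$ are independent. By the Claim, for fixed $V$ and $W$ the
inequality in (\ref{near}) thus has probability at most
$(60\beta^{3/2}\varepsilon)^{rN}$. We sum over $Z$, $V$ and $W$, and recall
that $2rk=rN/2$. The probability that $u$ is bad is at most
$$
{\rm e}^{rN}\Big(\frac{3\beta^{1/2}}\varepsilon\Big)^{rN/2}
\big(60\beta^{3/2}\varepsilon\big)^{rN}
\le\big(300\,\beta^{7/4}\varepsilon^{1/2}\big)^{rN}=2^{-rN},
$$
as required.
\pend

\end{document}
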